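\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{prob}{Problem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathop{\mathbb E}}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ccal}{\mathcal C}
\newcommand{\rr}{\mathbf r}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\iprod}[2]{\left\langle#1,#2\right\rangle}
\newcommand{\st}{:\;}

\title{Removing the logarithm from the discretization of $L_p$ norms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By results of Bourgain, Lindenstrauss and Milman, Talagrand, and Zvavitch, every $d$-dimensional subspace of $L_p$ embeds almost isometrically in $\ell_p^N$, where $N$ is $d^{\max\{1,p/2\}}$ times a logarithmic factor. Whether this factor is needed is a long-standing question. It is known to be superfluous when $p$ is even, and, by a recent result of Reis and Rothvoss, when $p=1$.

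For averages of positive semi-definite matrices, Ivanov, Nasz\'odi and Polyanskii showed that a logarithm is needed, by placing all sign patterns on the diagonals. We first prove that such patterns are, in a sense, the only obstruction to shortening a sum of non-negative functions.

We deduce that for every $0<p\leq2$, the $L_p$ norm on a $d$-dimensional subspace is reproduced with error $\eps$ by $Cd/\eps^2$ weighted points, where $C$ is a universal constant.

Finally, by a different count of patterns, we obtain the optimal order $d^{p/2}$ for every $p>3$. For $2<p\leq3$, we reduce the power of the logarithm, but do not remove it.
\end{abstract}

\maketitle

\section{Introduction}

We write $[m]=\{1,\ldots,m\}$, and we denote the Euclidean norm of a vector $x$ by $|x|$, and its $\ell_p$ norm by $\norm{x}_p$. Throughout, $\rr=(r_1,\ldots,r_m)$ is a vector of independent uniform signs. The letters $c,C$ stand for positive constants, which may change from line to line and depend only on their subscripts.

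Let $0<p<\infty$ and $0<\eps<1$. Denote by $N_p(d,\eps)$ the least $N$ with the following property. For every $d$-dimensional subspace $V$ of any real space $L_p(\Omega,\mu)$, there are points $\omega_1,\ldots,\omega_N\in\Omega$ and weights $w_1,\ldots,w_N\geq0$ such that
\begin{equation}\label{eq:discr}
(1-\eps)\norm{f}_p^p\leq\sum_{i=1}^N w_i|f(\omega_i)|^p\leq(1+\eps)\norm{f}_p^p
\quad\mbox{for all } f\in V.
\end{equation}
Here point values are defined by fixing representatives of a basis of $V$. In particular, \eqref{eq:discr} gives an almost isometric embedding of $V$ in $\ell_p^N$.

Fix $\eps\leq1/2$ for the moment. Clearly $N_p(d,\eps)\geq d$, and for $p>2$, Euclidean subspaces show that $N_p(d,\eps)\geq c_pd^{p/2}$, see \cite{BDGJN77}. Random sampling comes within a logarithm of these bounds. It gives the order $d^{p/2}\ln d$ for $p>2$ (Bourgain, Lindenstrauss and Milman \cite{BLM89}), $d\ln d$ for $p=1$ (Talagrand \cite{Ta90}), and $d\ln d\,(\ln\ln d)^2$ for $1<p<2$ (Talagrand \cite{Ta95}) and for $0<p<1$ (Zvavitch \cite{Zv00}). The question whether the logarithmic factors can be removed goes back to these works; see the survey \cite{JS01}.

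For $p=2$, the task is to approximate the identity by a short sum of rank one matrices. Here the logarithm in Rudelson's sampling theorem \cite{Ru99} was removed by Batson, Spielman and Srivastava \cite{BSS14}, and Schechtman \cite{Sc11} deduced the order $d^{p/2}$ for all even $p$. Recently, Reis and Rothvoss \cite{RR26} obtained $N_1(d,\eps)\leq Cd\eps^{-2}\ln(2/\eps)$. To our knowledge, the order of $N_p(d,\eps)$ was not known for any other $p$.

In the opposite direction, Ivanov, Nasz\'odi and Polyanskii \cite{INP20} proved that for positive semi-definite matrices of bounded norm and arbitrary rank, no choice of the sample removes the logarithm. They embed $\ell_1^k$ in the diagonal matrices, with one diagonal position for each sign sequence, and add the identity. Thus, reading one position across all their matrices, we see a non-negative vector that displays a prescribed sign pattern.

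Our first result is a criterion that also involves sign patterns. The following quantity measures how well a cone of non-negative vectors can display sign patterns.

\begin{defn}
For a convex cone $\Ccal\subseteq[0,\infty)^m$, set
\[
\rho(\Ccal)=\EE_{\rr}\,\sup_{t\in\Ccal}\sum_{i=1}^m r_i\min\{t_i,1\}.
\]
A vector $y\in[-1,1]^m$ is a \emph{partial coloring of $\Ccal$ with error $\delta$} if $|\iprod{y}{t}|\leq\delta\norm{t}_1$ for all $t\in\Ccal$. A coordinate $i$ is \emph{colored} if $|y_i|=1$.
\end{defn}

\begin{thm}\label{thm:cone}
Let $\Ccal\subseteq[0,\infty)^m$ be a convex cone and $\delta>32\rho(\Ccal)/m$. Then $\Ccal$ has a partial coloring with error $\delta$ and at least $m/4$ colored coordinates.
\end{thm}

The proof shows that if there is no such coloring, then every sign vector agrees, on most coordinates, with a difference of two moderately small elements of $\Ccal$. For $p\leq2$, stable random variables exclude this possibility, and we obtain our main result.

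\begin{thm}\label{thm:small}
There is a universal constant $C$ such that, for all $0<p\leq2$, $d\geq1$ and $0<\eps<1$,
\[
N_p(d,\eps)\leq\frac{Cd}{\eps^2}.
\]
\end{thm}

For $p=1$, this says that every zonoid in $\R^d$ is approximated within a factor $1+\eps$ by a sum of $Cd/\eps^2$ segments, which removes the factor $\ln(2/\eps)$ from the bound quoted above. For $p=2$, we get another proof of the existence statement of \cite{BSS14}, with a worse constant.

There are no $p$-stable variables for $p>2$, and in this range we count the relevant patterns directly.

\begin{thm}\label{thm:large}
Let $p>2$, and let $\beta\in[0,1]$ satisfy $\beta>3-p$. Then, for all $d\geq1$ and $0<\eps<1$,
\[
N_p(d,\eps)\leq \frac{C_{p,\beta}\,d^{p/2}}{\eps^{6}}\ln^\beta\frac{2d}{\eps}.
\]
In particular, $N_p(d,\eps)\leq C_p\,d^{p/2}/\eps^6$ for every $p>3$.
\end{thm}

Thus, for fixed $\eps\leq 1/2$, the order of $N_p(d,\eps)$ is $d^{\max\{1,p/2\}}$ for every $p\notin(2,3]$. In the remaining interval, we only lower the exponent of the logarithm from $1$ to $3-p+o(1)$, and we leave the following open.

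\begin{prob}
Is $N_p(d,1/2)\leq C_p\,d^{p/2}$ for $2<p\leq3$?
\end{prob}

Several of our tools come from earlier work. Repeated shortening of the sum appears in \cite{Ta90}, and with partial colorings in \cite{RR20,RR26}. Eldan and Singh \cite{ES18} found partial colorings by maximizing a random linear functional. Passing from a family to its cone is akin to the use of union-closed families in \cite{BG25}. Stable variables are a classical tool for embedding and sketching $L_p$ norms \cite{BDK66,In06}. For $p>2$, we use a variant of the perceptron argument \cite{No62}, and a union bound over connected sets as in \cite{BL06}.

Theorem~\ref{thm:cone} is proved in Section~\ref{sec:cone}, which ends with an example showing that sign patterns are a real obstruction. In Section~\ref{sec:small}, we pass from partial colorings to \eqref{eq:discr} and prove Theorem~\ref{thm:small}. Section~\ref{sec:large} is devoted to Theorem~\ref{thm:large}.

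\section{Sign patterns in a cone -- Proof of Theorem~\ref{thm:cone}}\label{sec:cone}

We use the contraction principle in the form without absolute values, see \cite[Theorem~4.12 and its proof]{LT91}.

\begin{thm}[Contraction principle]\label{thm:contr}
If $A\subset\R^m$ is bounded and $\phi:\R\to\R$ is $L$-Lipschitz, then
\[
\EE_{\rr}\,\sup_{a\in A}\sum_{i=1}^m r_i\phi(a_i)\leq L\EE_{\rr}\,\sup_{a\in A}\sum_{i=1}^m r_ia_i.
\]
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:cone}]
The points of $[-1,1]^m$ with at least $m/4$ colored coordinates form a compact set, and $\rho$ is monotone under inclusion. Hence we may assume that $\Ccal$ is generated by finitely many vectors $f^1,\ldots,f^M$. Since $\norm{\cdot}_1$ is additive on $\Ccal$, the partial colorings with error $\delta$ form the polytope
\[
P=\left\{y\in[-1,1]^m\st |\langle y,f^\ell\rangle|\leq\delta\|f^\ell\|_1\mbox{ for all }\ell\in[M]\right\}.
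\]
Suppose that every point of $P$ has fewer than $m/4$ colored coordinates.

Fix a sign vector $\rr$. Let $y$ maximize $\iprod{\rr}{\cdot}$ on $P$, and let $I$ be the set of its colored coordinates. By linear programming duality and complementary slackness, there are $t,t'\in\Ccal$ and a vector $u$ supported on $I$ such that
\begin{equation}\label{eq:dual}
\rr=t-t'+u\quad\mbox{ and }\quad
\delta\left(\norm{t}_1+\norm{t'}_1\right)+\norm{u}_1=\iprod{\rr}{y}\leq m.
\end{equation}

Set $T=4/\delta$. By \eqref{eq:dual}, the set $I'=\{i\st\max\{t_i,t_i'\}>T\}$ has at most $m/4$ elements. Let $\chi(a)=\max\{-1,\min\{a,1\}\}$, and consider the numbers
\[
r_i\,\chi\big(\min\{t_i,T\}-\min\{t'_i,T\}\big),\qquad i\in[m].
\]
All of them are at least $-1$. For $i\notin I$, we have $t_i-t_i'=r_i$, so the number is non-negative, and it equals $1$ if also $i\notin I'$. Their sum is therefore at least $m/2-m/4$. As this holds for every $\rr$,
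\begin{align*}
\frac m4&\leq\EE_{\rr}\sup_{t,t'\in\Ccal}\sum_{i=1}^m r_i\,\chi\big(\min\{t_i,T\}-\min\{t'_i,T\}\big)\\
&\stackrel{\mbox{(C)}}{\leq}\EE_{\rr}\sup_{t,t'\in\Ccal}\sum_{i=1}^m r_i\big(\min\{t_i,T\}-\min\{t'_i,T\}\big)
\stackrel{\mbox{(S)}}{=}2T\rho(\Ccal)=\frac{8\rho(\Ccal)}{\delta}.
\end{align*}
Step (C) is Theorem~\ref{thm:contr}, and (S) uses the symmetry of $\rr$ and the equality $T\Ccal=\Ccal$. This contradicts the choice of $\delta$.
\end{proof}

\subsection{Sign patterns do obstruct}
The following is a simplified form of the example in \cite{INP20}. Let $\Ccal$ be generated by the vectors $(1,\ldots,1)+s$, where $s\in\{\pm1\}^m$. Then $\rho(\Ccal)=m/2$. Moreover, $\Ccal$ contains the standard basis, so a partial coloring with even one colored coordinate has error at least $1$.

The same cone is generated by the standard basis itself, on which the supremum defining $\rho$ is at most $1$. Thus, it is essential to take the supremum over the whole cone, and not only over its generators.

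\section{Small exponents -- Proof of Theorem~\ref{thm:small}}\label{sec:small}

For a subspace $V\subseteq\R^m$, let $\Ccal_p(V)$ be the set of finite sums of vectors $(|z_1|^p,\ldots,|z_m|^p)$ with $z\in V$. It is a convex cone, and $y\in[-1,1]^m$ is a partial coloring of it with error $\delta$ exactly when
\begin{equation}\label{eq:pc}
\Big|\sum_{i=1}^m y_i|z_i|^p\Big|\leq\delta\norm{z}_p^p\quad\mbox{for all }z\in V.
\end{equation}
We state the standard iteration in a form that also serves Section~\ref{sec:large}.

\begin{lem}\label{lem:iterate}
Let $p>0$ and $N\geq d$. Assume that for every $m>N$ and every $d$-dimensional $V\subseteq\R^m$, the cone $\Ccal_p(V)$ has a partial coloring with error $\delta(m)$ and at least $m/8$ colored coordinates. If $m^{1/12}\delta(m)$ is non-increasing on $[N,\infty)$ and $\delta(N)\leq c\eps$, where $c$ is a small universal constant, then $N_p(d,\eps)\leq N$.
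\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:iterate}]
Let $f_1,\ldots,f_d$ be a basis of a subspace of $L_p(\Omega,\mu)$, and set $F=\sum_k|f_k|^p$. Draw points independently with density proportional to $F$. The functions $x\mapsto|\sum_kx_kf_k(\omega)|^p/F(\omega)$ are uniformly bounded and equicontinuous on the unit sphere of $\R^d$, and their mean is positive there. So the law of large numbers holds uniformly in $x$, and gives \eqref{eq:discr} with error $\eps/4$ and finitely many points. Multiplying the $i$-th coordinate by $w_i^{1/p}$, we arrive at a subspace $V$ of some $\R^m$.

If $m>N$, take a partial coloring $y$ as in the assumption. Replacing $y$ by $-y$ if needed, we have $y_i=-1$ for at least $m/16$ indices. Multiply the $i$-th coordinate by $(1+y_i)^{1/p}$, and delete the coordinates with $y_i=-1$. By \eqref{eq:pc}, each $\norm{z}_p^p$ changes by a factor between $1-\delta(m)$ and $1+\delta(m)$; in particular, the dimension remains $d$. Repeat until at most $N$ coordinates are left.

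The sizes $m_1>m_2>\cdots$ at which a step is made exceed $N$ and satisfy $m_{k+1}\leq\frac{15}{16}m_k$. Hence
\[
\sum_k\delta(m_k)\leq\delta(N)\sum_k(N/m_k)^{1/12}\leq C\delta(N)\leq\eps/4.
\]
The total factor thus lies between $1-\eps/2$ and $e^{\eps/2}\leq1+\eps$.
\end{proof}

The main point is that, for $p\leq2$, the cone $\Ccal_p(V)$ displays few sign patterns, even though it may span all of $\R^m$.

\begin{lem}\label{lem:stable}
If $0<p\leq2$ and $V\subseteq\R^m$ has dimension $d$, then $\rho(\Ccal_p(V))\leq C\sqrt{dm}$.
\end{lem}

We need a classical estimate. The sets $\{i\st a_i>0\}$, where $a$ ranges over a $k$-dimensional subspace $U\subseteq\R^m$, form a family of VC-dimension at most $k$. Hence, by Dudley's entropy bounds (see \cite{Du78} and \cite[Section~8.3]{Ve18}),
\begin{equation}\label{eq:vc}
\EE_{\rr}\,\max_{a\in U}\sum_{i=1}^m r_i\one\{a_i>0\}\leq C\sqrt{km}.
\end{equation}

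\begin{proof}[Proof of Lemma~\ref{lem:stable}]
Let $\xi$ be a symmetric $p$-stable variable, with characteristic function $e^{-|\theta|^p}$. Set
\[
W=|\xi|^p\quad\mbox{ and }\quad\Psi(\tau)=\EE e^{-\tau W}\quad(\tau\geq0).
\]

We first check that $W$ is of order one, uniformly in $p$. Let $g$ be a standard Gaussian variable independent of $\xi$, and let $a>0$. Computing $\EE\cos(g\xi a^{-1/p})$ in two ways gives
\[
\EE\exp\Big(-\tfrac12(W/a)^{2/p}\Big)=\EE\exp\big(-|g|^p/a\big).
\]
Since $|g|^p\geq\min\{g^2,1\}$ and $\EE|g|^p\leq1$, it follows that
\[
\PP(W\leq a)\leq\sqrt e\,\EE e^{-\min\{g^2,1\}/a}
\quad\mbox{ and }\quad
\PP(W\geq a)\leq\frac{1}{(1-e^{-1/2})\,a}.
\]
So $W$ lies in a fixed compact subinterval of $(0,\infty)$ with probability at least $1/2$. Therefore,
\[
-\Psi'(\tau)\geq\EE We^{-W}\geq c\quad\mbox{for }0<\tau\leq1.
\]
As $\Psi$ is continuous and strictly decreasing, there is a $(1/c)$-Lipschitz function $\phi$ on $\R$ with
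\begin{equation}\label{eq:invert}
\min\{\tau,1\}=\phi(\Psi(\tau))\quad\mbox{for all }\tau\geq0.
\end{equation}

Let $\eta=(\eta_1,\ldots,\eta_m)$ have independent positive coordinates with $\PP(\eta_i>u)=e^{-u^p}$ for $u\geq0$. Take any $t\in\Ccal_p(V)$, say $t_i=\sum_\ell|z^\ell_i|^p$ with $z^\ell\in V$. Let $\xi_\ell$ be independent copies of $\xi$, independent of $\eta$, and set
\[
Z=\sum_\ell\xi_\ell z^\ell.
\]
Then $Z$ takes values in $V$, and $Z_i$ has the distribution of $t_i^{1/p}\xi$. Hence $\Psi(t_i)=\PP(|Z_i|<\eta_i)$, and for every sign vector $\rr$,
\begin{equation}\label{eq:average}
\sum_{i=1}^m r_i\Psi(t_i)=\EE_{\eta,Z}\sum_{i=1}^m r_i\one\{|Z_i|<\eta_i\}
\leq\EE_\eta\,\max_{z\in V}\sum_{i=1}^m r_i\one\{|z_i|<\eta_i\}.
\end{equation}
The right hand side does not depend on $t$. Thus,
\[
\rho(\Ccal_p(V))\stackrel{\mbox{(C)}}{\leq}\frac1c\EE_{\rr}\sup_{t\in\Ccal_p(V)}\sum_{i=1}^m r_i\Psi(t_i)
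\stackrel{\eqref{eq:average}}{\leq}\frac1c\EE_\eta\EE_{\rr}\,\max_{z\in V}\sum_{i=1}^m r_i\one\{|z_i|<\eta_i\}
\stackrel{\mbox{(VC)}}{\leq}C\sqrt{dm}.
\]
In (C), we used \eqref{eq:invert} and Theorem~\ref{thm:contr}. For (VC), write
\[
\one\{|z_i|<\eta_i\}=\one\{\eta_i-z_i>0\}+\one\{\eta_i+z_i>0\}-1,
\]
and apply \eqref{eq:vc} twice, with $U=V+\R\eta$.
\end{proof}

By Lemma~\ref{lem:stable} and Theorem~\ref{thm:cone}, we may apply Lemma~\ref{lem:iterate} with $\delta(m)=C\sqrt{d/m}$ and with $N$ a large constant multiple of $d/\eps^2$. This proves Theorem~\ref{thm:small}.

\section{Large exponents -- Proof of Theorem~\ref{thm:large}}\label{sec:large}

In this section $p>2$. Given vectors $a_1,\ldots,a_m\in\R^d$ with $|a_i|\leq1$, and a number $K\geq2$, we write
\[
\norm{x}_*=\Big(\sum_{i=1}^m|\iprod{a_i}{x}|^p\Big)^{1/p}
\quad\mbox{ and }\quad
X=\{x\in\R^d\st|x|\leq1,\ \norm{x}_*^p\leq K\}.
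\]
We derive Theorem~\ref{thm:large} from the following statement, in which the dimension plays no role.

\begin{thm}\label{thm:free}
Let $m\geq3$, let $\beta\in[0,1]$ satisfy $\beta>3-p$, and let $q\geq8$ be an integer. Then there is $y\in[-1,1]^m$ with at least $m/4$ colored coordinates such that, for all $x\in X$,
\[
\Big|\sum_{i=1}^m y_i|\iprod{a_i}{x}|^p\Big|\leq C_{p,\beta}\left(\frac Kq+\sqrt{Kq^3\ln(qK)\ln^\beta m}\right).
\]
\end{thm}

The key is that each vector $(\iprod{a_i}{x})_i$ is uniformly close to a short signed sum of columns of one sparse matrix.

\begin{lem}\label{lem:local}
For every integer $T\geq2$, there are a number $\Delta\geq1$ with $\ln\Delta\leq C_p(T\ln T+\ln K)$ and a symmetric $m\times m$ matrix $H$ with at most $m\Delta$ non-zero entries, such that the following holds. For all $J\subseteq[m]$ and $x\in X$, there is $u\in\Z^m$ supported on $J$ with
\[
\norm{u}_1\leq16T^2\quad\mbox{ and }\quad|(Hu)_i-\iprod{a_i}{x}|\leq 2/T\ \mbox{ for all }i\in J.
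\]
\end{lem}

\subsection{Proof of Lemma~\ref{lem:local}}
Set $n=8T$, and consider the nested closed symmetric convex sets
\[
E_s=\{x\in\R^d\st\norm{x}_*\leq Kn^{2s}\},\qquad s=0,1,\ldots,n+1.
\]
Note that $X\subseteq E_0$. Let $a_i^s$ be the point of $E_s$ nearest to $a_i$. Since $0\in E_s$, both $|a_i^s|$ and $|a_i-a_i^s|$ are at most $1$. For $b\in E_s$, we have $\iprod{a_i-a_i^s}{b}\leq\iprod{a_i-a_i^s}{a_i^s}\leq1$. As $\pm n^2E_{s-1}=E_s$, this yields
\begin{equation}\label{eq:orth}
|\iprod{a_i-a_i^s}{b}|\leq n^{-2}\quad\mbox{for all }b\in E_{s-1}.
\end{equation}
Also, $a_i^s\in E_{s+1}$ gives $|a_i^{s+1}-a_i^s|^2\leq|a_i-a_i^s|^2-|a_i-a_i^{s+1}|^2$, and so
\begin{equation}\label{eq:energy}
\sum_{s=1}^n|a_i^{s+1}-a_i^s|^2\leq1.
\end{equation}
Define
\[
\hat a_i=\sum_{s=1}^n\frac{2(n-s+1)}{n^2}\,a_i^s\quad\mbox{ and }\quad
G_{ij}=\iprod{a_i}{\hat a_j}+\iprod{a_j}{\hat a_i}.
\]
The coefficients in $\hat a_i$ add up to at most $2$, so $|G_{ij}|\leq4$ and $\norm{\hat a_j}_*\leq2Kn^{2n}$.

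Fix $x\in X$, and put $z_i=\iprod{a_i}{x}$. We claim that
\begin{equation}\label{eq:almostpsd}
\iprod{Gw}{w}\geq\iprod{w}{z}^2-\frac{8\norm{w}_1^2}{n^2}\quad\mbox{for all }w\in\R^m.
\end{equation}
We may assume that $\norm{w}_1=1$. Set $v=\sum_iw_ia_i$ and $v^s=\sum_iw_ia_i^s$. By \eqref{eq:orth}, we have $\langle v^{s'},v^s\rangle\leq\iprod{v}{v^s}+n^{-2}$ whenever $s<s'$. By \eqref{eq:energy} and the triangle inequality, $\sum_{s=1}^n|v^{s+1}-v^s|^2\leq1$. Using $|v^s|^2\leq|v^{s+1}-v^s|^2+2\iprod{v^{s+1}}{v^s}$ for the diagonal terms, we see that $\bar v=\frac1n\sum_{s=1}^nv^s$ satisfies
\[
|\bar v|^2\leq\frac1{n^2}+\sum_{s=1}^n\frac{2(n-s+1)}{n^2}\Big(\iprod{v}{v^s}+\frac1{n^2}\Big)
\leq\frac12\iprod{Gw}{w}+\frac3{n^2}.
\]
On the other hand, \eqref{eq:orth} gives $|\iprod wz|=|\iprod vx|\leq|\bar v|+n^{-2}$. Thus $\iprod wz^2\leq2|\bar v|^2+2n^{-2}$, and \eqref{eq:almostpsd} follows.

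Now consider $F(w)=\iprod{Gw}{w}-2\iprod wz$. By \eqref{eq:almostpsd},
\begin{equation}\label{eq:lowerF}
F(w)\geq-1-\frac{\norm{w}_1^2}{8T^2}.
\end{equation}
Start with $w=0$. While there is $i\in J$ with $|(Gw-z)_i|>1/T$, change $w_i$ by $1/(4T)$, with the sign opposite to that of $(Gw-z)_i$. Each step decreases $F$ by at least
\[
\frac{2}{4T}\cdot\frac1T-\frac{4}{16T^2}=\frac1{4T^2}.
\]
After $16T^2$ steps, we would have $F(w)\leq-4$ and $\norm w_1\leq4T$, contradicting \eqref{eq:lowerF}. So the process stops earlier. At that moment, $u=4Tw$ is an integer vector supported on $J$ with $\norm u_1\leq16T^2$.

Finally, replace by zero the entries of $G$ of absolute value less than $1/(4T^2)$, and let $H$ be the resulting matrix divided by $4T$. Then $\norm{Hu-Gw}_\infty\leq1/T$, which gives the required approximation. Since $\sum_{i,j}|G_{ij}|^p\leq m(4Kn^{2n})^p$, the matrix $H$ has at most $m\Delta$ non-zero entries, where $\Delta=(16T^2Kn^{2n})^p$. Lemma~\ref{lem:local} follows.

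\subsection{Proof of Theorem~\ref{thm:free}}
We use the partial coloring lemma of \cite{LM15}. The version below, with countably many vectors and exactly colored coordinates, follows from the original one by compactness.

\begin{thm}[Lovett, Meka]\label{thm:LM}
Let $v_1,v_2,\ldots\in\R^k$ and $\lambda_1,\lambda_2,\ldots\geq0$ satisfy $\sum_\ell e^{-\lambda_\ell^2/16}\leq k/16$. Then there is $y\in[-1,1]^k$ with at least $k/2$ colored coordinates such that $|\iprod{y}{v_\ell}|\leq\lambda_\ell|v_\ell|$ for all $\ell$.
\end{thm}

For $j=0,1,\ldots$, define $\phi_j(0)=0$ and
\[
\phi_j(\tau)=|\tau|^p\max\big\{0,\,1-\big|j+\log_2|\tau|\big|\big\}\qquad(\tau\neq0).
\]
Then $\sum_j\phi_j(\tau)=|\tau|^p$ on $[-1,1]$. The function $\phi_j$ vanishes unless $2^{-j-1}\leq|\tau|\leq2^{-j+1}$, and it is $C_p2^{-j(p-1)}$-Lipschitz. We apply $\phi_j$ to vectors coordinatewise.

Let $H_j$ and $\Delta_j$ be given by Lemma~\ref{lem:local} with $T_j=2^jq$. Let $J$ be the set of those $i$ for which, for every $j$, the $i$-th row of $H_j$ has at most $2^{j+2}\Delta_j$ non-zero entries. Then
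\[
|J|\geq m-\sum_{j\geq0}2^{-j-2}m=m/2.
\]
We set $y_i=0$ for $i\notin J$, and from now on restrict all vectors to $J$ and all matrices to $J\times J$. Every row and column of $H_j$ has at most $D_j=\min\{m,2^{j+2}\Delta_j\}$ non-zero entries. The number $L_j=\ln(2^{j+10}D_j^4)$ is bounded both by $C_p(j+1)2^jq\ln(qK)$ and by $C(j+1)\ln m$. Hence
\begin{equation}\label{eq:Lj}
L_j\leq C_p(j+1)2^{(1-\beta)j}q\ln(qK)\ln^\beta m.
\end{equation}

Let $\Gamma_j$ be the graph on $J$ in which two indices are adjacent if the supports of the corresponding columns of $H_j$ meet. Each closed neighborhood in $\Gamma_j$ has at most $D_j^2$ elements. Let $U_{j,k}$ be the set of $u\in\Z^J$ with $\norm u_1=k$ whose support is connected in $\Gamma_j$. Such a support is the vertex set of a walk of $2k$ steps, where staying in place is allowed, and it carries at most $4^k$ vectors of $U_{j,k}$. So $|U_{j,k}|\leq m(4D_j^4)^k$, and
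\[
\sum_{j\geq0}\sum_{k\geq1}|U_{j,k}|e^{-kL_j}\leq m\sum_{j\geq0}\sum_{k\geq1}2^{-(j+8)k}\leq\frac m{64}\leq\frac{|J|}{16}.
\]
By Theorem~\ref{thm:LM}, there is $y\in[-1,1]^J$ with at least $m/4$ colored coordinates such that
\begin{equation}\label{eq:connected}
|\iprod{y}{\phi_j(H_ju)}|\leq4\sqrt{\norm u_1L_j}\;|\phi_j(H_ju)|
\end{equation}
for all $j,k$ and $u\in U_{j,k}$.

In fact, \eqref{eq:connected} holds for every $u\in\Z^J$. Indeed, write $u=\sum_\alpha u^\alpha$ according to the connected components of its support. The vectors $H_ju^\alpha$ have disjoint supports, so $\phi_j(H_ju)$ is the sum of the disjointly supported vectors $\phi_j(H_ju^\alpha)$. It remains to add the inequalities for the $u^\alpha$ and apply the Cauchy--Schwarz inequality.

Now let $x\in X$ and $z=(\iprod{a_i}{x})_{i\in J}$. For each $j$, Lemma~\ref{lem:local} provides a vector $z^j=H_ju^j$ with $u^j\in\Z^J$ and
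\[
\|u^j\|_1\leq16\cdot4^jq^2,\qquad\|z-z^j\|_\infty\leq2^{1-j}/q\leq2^{-j-2}.
\]
Both $\phi_j(z)$ and $\phi_j(z^j)$ are supported on $I_j=\{i\in J\st2^{-j-2}\leq|z_i|\leq2^{-j+2}\}$. Each index lies in at most five of these sets, so $\sum_j2^{-jp}|I_j|\leq C_pK$. Consequently,
\begin{equation}\label{eq:rounding}
\sum_{j\geq0}\|\phi_j(z)-\phi_j(z^j)\|_1\leq\frac{C_pK}{q}
\quad\mbox{ and }\quad|\phi_j(z^j)|^2\leq C_p2^{-jp}K.
\end{equation}
Combining \eqref{eq:Lj}, \eqref{eq:connected} and \eqref{eq:rounding}, we obtain
\begin{align*}
\Big|\sum_{i\in J}y_i|z_i|^p\Big|&\leq\frac{C_pK}q+C_p\sum_{j\geq0}\sqrt{4^jq^2L_j2^{-jp}K}\\
&\leq\frac{C_pK}q+C_p\sqrt{Kq^3\ln(qK)\ln^\beta m}\;\sum_{j\geq0}\sqrt{(j+1)2^{(3-p-\beta)j}}.
\end{align*}
The last series converges, because $\beta>3-p$. This proves Theorem~\ref{thm:free}.

\subsection{Proof of Theorem~\ref{thm:large}}
Let $V\subseteq\R^m$ have dimension $d$. Set
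\[
K=\frac{m}{2d^{p/2}}\quad\mbox{ and }\quad\kappa=\frac{K}{\ln^\beta m},
\]
and assume that $m\geq8$ and $\kappa\geq2$. By Lewis' theorem \cite{Le78}, there are $b_1,\ldots,b_m\in\R^d$ such that
\[
V=\big\{(\iprod{b_i}{x})_{i\in[m]}\st x\in\R^d\big\}
\quad\mbox{ and }\quad
\sum_{i=1}^m|b_i|^{p-2}\iprod{b_i}{x}^2=|x|^2\ \mbox{ for all }x.
\]
Taking traces, we get $\sum_i|b_i|^p=d$. Hence $M=\{i\st|b_i|^p\leq2d/m\}$ has at least $m/2$ elements. For $i\in M$, put $a_i=(m/(2d))^{1/p}b_i$, so that $|a_i|\leq1$.

Let $z=(\iprod{b_i}{x})_{i\in[m]}$ satisfy $\norm z_p=1$. By H\"older's inequality, $|x|^2\leq d^{1-2/p}$. Thus $x'=d^{1/p-1/2}x$ satisfies
\[
|x'|\leq1\quad\mbox{ and }\quad|\iprod{a_i}{x'}|^p=K|z_i|^p\ \mbox{ for }i\in M.
\]
In particular, $x'$ belongs to the set $X$ associated with $(a_i)_{i\in M}$ and $K$.

If $\beta=0$, let $\beta'=0$, and otherwise fix $\beta'$ with $\max\{0,3-p\}<\beta'<\beta$. Let $q=8\lceil\kappa^{1/6}\rceil$. Since $\ln(qK)\leq C\ln\kappa+\beta\ln\ln m$, we have
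\[
\ln(qK)\ln^{\beta'}m\leq C_{p,\beta}\ln\kappa\,\ln^\beta m.
\]
Apply Theorem~\ref{thm:free} to $(a_i)_{i\in M}$ with $\beta'$ and $q$, and extend $y$ by zero. We obtain \eqref{eq:pc} with at least $m/8$ colored coordinates, and with error at most
\[
C_{p,\beta}\left(\kappa^{-1/6}+\kappa^{-1/4}\sqrt{\ln\kappa}\right)
\leq C_{p,\beta}\left(\frac{d^{p/2}\ln^\beta m}{m}\right)^{1/6}=:\delta(m).
\]

The function $m^{1/12}\delta(m)$ is non-increasing for $m\geq8$. Take $N=A\,d^{p/2}\eps^{-6}\ln^\beta(2d/\eps)$, with $A$ large in terms of $p$ and $\beta$. Then $\delta(N)\leq c\eps$, and the assumptions $m\geq8$ and $\kappa\geq2$ hold for all $m>N$. Lemma~\ref{lem:iterate} now yields Theorem~\ref{thm:large}.

\end{document}
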